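\documentclass[11pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\MAX}{\mathrm{MAX}}
\DeclareMathOperator{\dor}{dor}
\DeclareMathOperator{\BD}{BD}
\newcommand{\rest}{{\upharpoonright}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{utheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Hilbert's tenth problem for partition regularity]{Ample ultrafilters and Hilbert's tenth problem for partition regularity}
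\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{partition regularity, Diophantine equations, undecidability, ultrafilters, divisibility, congruence}
\subjclass[2020]{Primary: 05D10, 11U05. Secondary: 54D80, 03D35, 03H15}

\begin{document}
\begin{abstract}
We prove, unconditionally, that no algorithm decides whether a polynomial equation is partition regular over $\N$, even in degree $4$ and in a fixed number of variables. In fact, the degree of regularity in a one-parameter family of equations can be any lower semicomputable function. The sets of parameters for which such a family is partition regular, density regular, or Ramsey partition regular are exactly the $\Pi^0_2$, the $\Pi^1_1$, and the $\Pi^1_2$ sets, respectively. The proofs use a class of self-divisible ultrafilters, which we call \emph{ample}, and a form of the Davis--Putnam--Robinson--Matiyasevich theorem whose witnesses may be taken in any member of one of them.
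\end{abstract}
\maketitle

In~\cite{selfdiv}, Di Nasso, Luperi Baglini, Mennuni, Pierobon and Ragosta singled out the self-divisible ultrafilters as the moduli for which congruences in $\beta\Z$ behave well, and proposed looking for applications to Ramsey theory. The problem behind much of the work on the arithmetic of $\beta\Z$ is to extend Rado's theorem~\cite{rado}, which decides the partition regularity of linear equations, to all polynomial equations. Ultrafilters have supplied general necessary conditions~\cite{DL,BLM}, and several nonlinear configurations are known to be partition regular~\cite{moreira,quotients,openai}. In this paper we show that no effective extension of Rado's theorem exists, and we determine exactly how complicated the problem is.

Let $P\in\Z[x_1,\ldots,x_n]$. The equation $P=0$, or simply $P$, is \emph{$r$-regular} iff every $r$-colouring of $\N$ admits a monochromatic solution. Its \emph{degree of regularity} $\dor(P)\in\omega\cup\{\infty\}$ is the supremum of these $r$, with $\sup\emptyset=0$, and $P$ is \emph{partition regular} iff $\dor(P)=\infty$. We call $P$ \emph{density regular} iff every set of positive upper Banach density contains a solution with pairwise distinct coordinates. Following~\cite{witnesses}, we call $P$ \emph{Ramsey partition regular} (in $x_1,x_2$) iff every finite colouring of $\N$ has a class $A$ and an infinite $H\subseteq A$ such that every pair $x_1<x_2$ from $H$ extends to a solution in $A^n$.

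By a \emph{family} we mean a polynomial $P\in\Z[a,x_1,\ldots,x_n]$, and $P_a$ denotes its specialisation at $a\in\N$. A function $f\colon\N\to\omega\cup\{\infty\}$ is \emph{lower semicomputable} iff $\{(a,r)\in\N^2:r\le f(a)\}$ is computably enumerable.

\begin{utheorem}[Theorems~\ref{thm:dor}, \ref{thm:density} and~\ref{thm:ramsey}, Corollary~\ref{co:pr}]
Let $f\colon\N\to\omega\cup\{\infty\}$ and $S\subseteq\N$.
\begin{enumerate}
\item There is a family with $\dor(P_a)=f(a)$ for all $a$ if and only if $f$ is lower semicomputable.
\item There is a family with $S=\{a:P_a\text{ is partition regular}\}$ if and only if $S$ is $\Pi^0_2$.
\item There is a family with $S=\{a:P_a\text{ is density regular}\}$ if and only if $S$ is $\Pi^1_1$.
\item There is a family with $S=\{a:P_a\text{ is Ramsey partition regular}\}$ if and only if $S$ is $\Pi^1_2$.
\end{enumerate}
In each case the family may be taken of degree at most $4$.
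\end{utheorem}

The closest earlier work is by Farhangi, Jackson and Mance~\cite{FJM}. They proved that partition regularity of homogeneous equations over $\Z\setminus\{0\}$ is undecidable \emph{provided} that Hilbert's tenth problem over $\Q$ is, and obtained unconditional $\Pi^0_2$-completeness over rings such as $\mathbb F_q[t]$. We borrow their idea of simulating rational unknowns by ratios formed from monochromatic ones. What we add is a way of forcing these ratios to be integers without destroying partition regularity. As a result, we need nothing about Hilbert's tenth problem over $\Q$, and we obtain exact representations rather than reductions.

In more detail, Section~\ref{sec:prelim} lists the results that we quote. In Section~\ref{sec:pell} we show that an integrality test which is only guaranteed to accept the multiples of some unknown $N$ is enough to define $\Z$ in $\Q$. In Section~\ref{sec:ample} we find such a test inside every member of an ample ultrafilter, and deduce (1) and (2). Section~\ref{sec:eg} contains examples, among them the failure of the polynomial analogue of Rado's boundedness conjecture. Parts (3) and (4) are proven in Sections~\ref{sec:density} and~\ref{sec:ramsey}, and Section~\ref{sec:end} discusses what is left open.

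\section{Preliminaries}\label{sec:prelim}

We keep the conventions of~\cite{selfdiv}, whose main theorem we do not need. Thus $0\notin\N$ and $\omega=\N\cup\{0\}$, the operations on $\beta\N$ are $\oplus$ and $\odot$, and $b\models w$ means that $b\in{}^*\N$ generates $w$, in a $(2^{\aleph_0})^+$-saturated extension. An ultrafilter $w$ is \emph{self-divisible} iff $\{n:n\N\in w\}\in w$, and belongs to $\MAX$ iff $n\N\in w$ for all $n\in\N$. For $D\subseteq\Z$ we write $D\cdot D=\{dd':d,d'\in D\}$. We abbreviate ``computably enumerable'' to ``c.e.'', and all pointclasses are lightface.

A set is \emph{thick} iff it contains arbitrarily long intervals, and $A$ is \emph{piecewise syndetic} iff $A-\{1,\ldots,g\}$ is thick for some $g$.

\begin{fact}[{\cite[Chapters~4 and~15]{HS}, \cite[Chapter~8]{furstenberg}}]\label{fact:central}
Every thick subset of $\N$ belongs to a minimal idempotent of $(\beta\N,\oplus)$. Every member of such an idempotent is piecewise syndetic, and contains a solution of every finite homogeneous linear system over $\Q$ which satisfies Rado's columns condition.
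\end{fact}

\begin{fact}[Davis--Putnam--Robinson--Matiyasevich, see~\cite{davis}]\label{fact:dprm}
For every c.e.\ set $W\subseteq\Z^k$ there is a polynomial $F$ over $\Z$ such that $x\in W$ if and only if $F(x,t)=0$ for some tuple $t$ of integers.
\end{fact}

Let $\varepsilon=2+\sqrt3$ and, for $n\in\Z$, write $\varepsilon^n=X_n+Y_n\sqrt3$ with $X_n,Y_n\in\Z$. Then $X_{-n}=X_n$ and $1=X_0<X_1<X_2<\cdots$.

\begin{fact}[see~\cite{davis}]\label{fact:pell}
The integer solutions of $X^2-3Y^2=1$ are the pairs $(\pm X_n,\pm Y_n)$ with $n\in\omega$.
\end{fact}

The remaining facts are only used in Sections~\ref{sec:density} and~\ref{sec:ramsey}. Upper Banach density is denoted by $\BD$.

\begin{fact}[{Correspondence principle, \cite[Chapter~3]{furstenberg}}]\label{fact:corr}
For every $A\subseteq\N$ there are an invertible measure-preserving transformation $T$ of a probability space $(\Omega,\mu)$ and a measurable set $E$ with $\mu(E)=\BD(A)$ such that $\BD(A\cap(A-d))\ge\mu(E\cap T^{-d}E)$ for all $d\in\Z$.
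\end{fact}

\begin{fact}[Lov\'asz~\cite{lovasz}]\label{fact:kneser}
Let $k,m\ge1$. If the $k$-element subsets of a set of size $2k+m$ are coloured with at most $m+1$ colours, then two disjoint ones have the same colour.
\end{fact}

\begin{fact}[Normal forms, see~\cite{moschovakis}]\label{fact:nf}
Let $S\subseteq\N$.
\begin{enumerate}
\item If $S$ is $\Pi^1_1$, there are uniformly computable trees $T_a\subseteq\omega^{<\omega}$ such that $a\in S$ if and only if $T_a$ has no infinite branch.
\item If $S$ is $\Pi^1_2$, there are uniformly computable trees $T_a$ on $2\times\omega$ such that $a\in S$ if and only if, for every $\alpha\in2^\omega$, there is $\beta\in\omega^\omega$ such that $(\alpha,\beta)$ is a branch of $T_a$.
\end{enumerate}
\end{fact}

\section{Congruences that detect integers}\label{sec:pell}

A polynomial expression in monochromatic unknowns is certainly an integer. However, if the unknowns generate an ultrafilter in $\MAX$, then its value is congruent to its constant term modulo every $n\in\N$, so it cannot stand for an arbitrary integer. We get around this by using one divisibility, with quotient congruent to $1$, to force another, whose quotient is free to vary.

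The properties of the Pell equation that we use are classical; they underlie Fact~\ref{fact:dprm}, as well as Denef's definitions of $\Z$ in quadratic rings~\cite{denef}.

\begin{lemma}\label{lemma:div}
Let $(X,Y)$ and $(X',Y')$ be integer solutions of $X^2-3Y^2=1$, with $Y\ne0$. If $X\mid X'$, then $Y\mid Y'$.
\end{lemma}
\begin{proof}
By Fact~\ref{fact:pell}, we may assume that the solutions are $(X_m,Y_m)$ and $(X_n,Y_n)$, with $m\ge1$ and $n\ge0$. In $\Z[\sqrt3]$ we have
\[
\varepsilon^{2m}=2X_m\varepsilon^m-1\equiv-1\pmod{X_m}.
\]
Choose $j\equiv n\pmod{2m}$ with $-m<j\le m$. Then $X_n\equiv\pm X_j\pmod{X_m}$, so $X_m\mid X_{|j|}$. This forces $|j|=m$, hence $m\mid n$. Since $\varepsilon^m\equiv X_m\pmod{Y_m}$, we get $\varepsilon^n\equiv X_m^{n/m}\pmod{Y_m}$, and comparing the coefficients of $\sqrt3$ gives $Y_m\mid Y_n$.
\end{proof}

\begin{definition}
A set $I\subseteq\Z$ is a \emph{test set} iff it contains all positive multiples of some $N\in\N$.
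\end{definition}

The point of the next statement is that the formula does not depend on $N$.

\begin{proposition}\label{pr:defZ}
Let $I$ be a test set and $t\in\Q$. Then $t\in\Z$ if and only if there are $X,Y,p,q,s,e\in\Q$ such that
\begin{gather}
X^2-3Y^2=1,\qquad (pX)^2-3(qY)^2=1,\qquad sY=1,\qquad (e-t)(e-t-1)=0,\label{eq:pell}\\
X-1\in I,\qquad p-1\in I,\qquad q-e\in I.\label{eq:test}
\end{gather}
\end{proposition}
\begin{proof}
Assume \eqref{eq:pell} and \eqref{eq:test}. Because $I\subseteq\Z$, the numbers $X$ and $p$ are integers. Therefore so are $3Y^2$ and $3(qY)^2$ and, as $3$ is squarefree, so are $Y$ and $qY$. Moreover $Y\neq0$. Lemma~\ref{lemma:div}, applied to $(X,Y)$ and $(pX,qY)$, yields $q\in\Z$. Hence $e\in\Z$, and $t\in\{e,e-1\}$ is an integer.

Conversely, let $t\in\Z$, and suppose that $I$ contains the positive multiples of $N$. Let $e$ be the odd element of $\{t,t+1\}$, and choose $k>|e|$ with $k\equiv e\pmod{2N}$. In particular, $k$ is odd and $k\ge3$. Since $\varepsilon$ is a unit and $\Z[\sqrt3]/(N)$ is finite, there is $m\ge1$ with $\varepsilon^m\equiv1\pmod N$. Set
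\[
X=X_m,\qquad Y=Y_m,\qquad p=X_{km}/X,\qquad q=Y_{km}/Y,\qquad s=1/Y.
\]
Then \eqref{eq:pell} holds. Expanding $(X+Y\sqrt3)^k$, and using that $k$ is odd, we find $c,c'\in\omega$ such that
\[
p=X^{k-1}+cY^2,\qquad q=kX^{k-1}+c'Y^2.
\]
Modulo $N$ we have $X\equiv1$ and $Y\equiv0$, so $p\equiv1$ and $q\equiv k\equiv e$. Finally $X>1$, $p>1$ and $q\ge k>e$, so the three numbers in \eqref{eq:test} are positive multiples of $N$.
\end{proof}

\begin{corollary}\label{co:system}
For every c.e.\ set $W\subseteq\Z^k$ there are $n\ge k$, a set $J\subseteq\{1,\ldots,n\}$, and polynomials $Q_1,\ldots,Q_h\in\Z[t_1,\ldots,t_n]$ of degree at most $2$ with the following property. If $D\subseteq\Z$ is such that $D\cdot D$ is a test set, and $x\in\Z^k$, then $x\in W$ if and only if some $t\in\Q^n$ satisfies
\begin{equation}\label{eq:system}\tag{$\dagger$}
Q_i(t)=0\quad(i\le h),\qquad t_j=x_j\quad(j\le k),\qquad t_j\in D\quad(j\in J).
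\end{equation}
\end{corollary}
\begin{proof}
Take $F$ from Fact~\ref{fact:dprm}. Let its unknowns range over $\Q$, and attach to each of them a copy of \eqref{eq:pell} and \eqref{eq:test}, with $I=D\cdot D$. By Proposition~\ref{pr:defZ}, the resulting system is solvable exactly when $x\in W$.

Replace each condition $b\in I$ by $b=dd'$, where $d,d'$ are new unknowns required to lie in $D$. Replace each $x_j$ by a new unknown $t_j$, subject to $t_j=x_j$. Finally, lower all degrees to at most $2$ by repeatedly naming a product of two unknowns with a new one. None of these steps depends on $D$ or $x$.
\end{proof}

\section{Ample ultrafilters}\label{sec:ample}

In order to solve \eqref{eq:system} inside a set $A$, we need $A$ to simulate rational numbers and to provide a test set.

\begin{definition}
A set $A\subseteq\N$ is \emph{ample} iff the following hold.
\begin{enumerate}
\item[(A1)] For all $n$ and all $t_1,\ldots,t_n\in\Q$ there is $d\in A$ such that $t_1d,\ldots,t_nd\in A-A$.
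\item[(A2)] The set $(A-A)\cdot(A-A)$ is a test set.
\end{enumerate}
An ultrafilter $w\in\beta\N$ is \emph{ample} iff all of its members are.
\end{definition}

\begin{remark}\label{rem:ample}
Ample sets are infinite, and supersets and dilates of ample sets are ample. Hence, if $w$ is ample, so is $k\odot w$ for every $k\in\N$. Applying (A1) with $t_1=1$ to a residue class shows that ample ultrafilters lie in $\MAX$. In particular, they are self-divisible.
\end{remark}

Fish~\cite{fish} proved that every set of positive density satisfies (A2). The next lemma isolates his argument.

\begin{lemma}\label{lemma:fish}
Let $D\subseteq\Z$ and $g,d\in\N$. Suppose that $D$ meets $\{b,2b,\ldots,gb\}$ for every $b\in\N$, and that $(g!/j)d\in D$ for $1\le j\le g$. Then $D\cdot D$ is a test set.
\end{lemma}
\begin{proof}
Given $b\in\N$, pick $j\le g$ with $jb\in D$. Then $g!\,d\,b=(jb)\cdot(g!/j)d\in D\cdot D$.
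\end{proof}

\begin{proposition}\label{pr:exist}
Every minimal $\oplus$-idempotent is ample. Consequently, every thick set belongs to an ample ultrafilter.
\end{proposition}
\begin{proof}
Let $A$ belong to a minimal $\oplus$-idempotent. Consider the linear system $y_i-y_i'=t_id$, for $i\le n$, in the unknowns $d,y_i,y_i'$. The columns of the $y_i$ and $y_i'$ add up to zero and span $\Q^n$, so the columns condition holds, and Fact~\ref{fact:central} gives (A1).

By the same fact, $A-\{1,\ldots,g\}$ is thick for some $g$. Given $b\in\N$, there are therefore $c$ and $e_0,\ldots,e_g\in\{1,\ldots,g\}$ such that $c+ib+e_i\in A$ for $0\le i\le g$. Two of the $e_i$ coincide, so $A-A$ meets $\{b,\ldots,gb\}$. Now (A1), applied to the numbers $g!/j$, supplies the other hypothesis of Lemma~\ref{lemma:fish}, and (A2) follows.
\end{proof}

We can now strengthen Fact~\ref{fact:dprm}. Note that one polynomial works for all ample sets at once.

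\begin{theorem}\label{thm:dprm}
For every c.e.\ set $W\subseteq\Z^k$ there are $l$ and a polynomial $P(x,y)$ over $\Z$, in $k+l$ variables and of degree at most $4$, such that the following are equivalent for $x\in\Z^k$.
\begin{enumerate}
\item We have $x\in W$.
\item For every ample set $A$ there is $y\in A^l$ with $P(x,y)=0$.
\item There is $y\in(\Z\setminus\{0\})^l$ with $P(x,y)=0$.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $n$, $J$ and the $Q_i$ from Corollary~\ref{co:system}. The tuple $y$ will consist of unknowns $d$, $y_j,y_j'$ for $j\le n$, and $z_j,z_j'$ for $j\in J$. Put $L_j=y_j-y_j'$, and let $P$ be the sum of the squares of
\begin{equation}\label{eq:quadrics}
\begin{aligned}
&d^2\,Q_i(L_1/d,\ldots,L_n/d)&&(i\le h),\\
&L_j-d\,x_j&&(j\le k),\\
&L_j-d\,(z_j-z_j')&&(j\in J).
\end{aligned}
\end{equation}
These are polynomials over $\Z$ of degree at most $2$.

To prove $(1)\Rightarrow(2)$, let $A$ be ample. By (A2) and Corollary~\ref{co:system}, there is a solution $t\in\Q^n$ of \eqref{eq:system} with $D=A-A$. For $j\in J$, choose $z_j,z_j'\in A$ with $z_j-z_j'=t_j$. By (A1), there are $d,y_j,y_j'\in A$ with $L_j=t_jd$ for all $j\le n$. Then all of \eqref{eq:quadrics} vanish.

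The implication $(2)\Rightarrow(3)$ holds because $\N$ is ample. For $(3)\Rightarrow(1)$, if $P(x,y)=0$ and $d\neq0$, then the numbers $t_j=L_j/d$ solve \eqref{eq:system} with $D=\Z$, and we apply Corollary~\ref{co:system} again.
\end{proof}

\begin{remark}
In terms of generators, if $w$ is ample and $x\in{}^*\Z^k$, then $x\in{}^*W$ if and only if $P(x,y)=0$ for some tuple $y$ all of whose entries generate $w$. Indeed, if $x\in{}^*W$, then by transfer the internal sets $\{y\in({}^*A)^l:P(x,y)=0\}$, for $A\in w$, have the finite intersection property, and saturation applies. The converse is the transfer of $(3)\Rightarrow(1)$.
\end{remark}

\begin{theorem}\label{thm:dor}
For $f\colon\N\to\omega\cup\{\infty\}$, the following are equivalent.
\begin{enumerate}
\item The function $f$ is lower semicomputable.
\item There is a family of degree at most $4$ with $\dor(P_a)=f(a)$ for all $a$.
\item There is a family with $\dor(P_a)=f(a)$ for all $a$.
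\end{enumerate}
\end{theorem}
\begin{proof}
The implication $(2)\Rightarrow(3)$ is trivial. By compactness, $P_a$ is $r$-regular if and only if there is $M$ such that every $r$-colouring of $\{1,\ldots,M\}$ admits a monochromatic solution. This is a c.e.\ condition on $(a,r)$, whence $(3)\Rightarrow(1)$.

Assume (1), and let $P(a,x,x',y)$ be given by Theorem~\ref{thm:dprm} for the c.e.\ set
\[
W=\{(a,x,x')\in\N^3: x'=2^jx\text{ for some integer }j\text{ with }1\le j\le f(a)\}.
\]
The unknowns of $P_a$ are $x$, $x'$ and the entries of $y$.

Let $1\le r\le f(a)$ be finite, and fix an $r$-colouring and an ample ultrafilter $w$. Two of the ultrafilters $2^i\odot w$, for $0\le i\le r$, contain the same colour class $A$; say those with indices $i<i'$. By Remark~\ref{rem:ample}, $A$ is ample. The set $\{b:2^ib\in A\text{ and }2^{i'}b\in A\}$ belongs to $w$, so we may pick $b$ in it and put $x=2^ib$ and $x'=2^{i'}b$. Then $(a,x,x')\in W$, and Theorem~\ref{thm:dprm} completes $x,x'$ to a solution of $P_a=0$ inside $A$. Therefore $\dor(P_a)\ge f(a)$.

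If $f(a)$ is finite, colour each number by its $2$-adic valuation modulo $f(a)+1$. Every solution of $P_a=0$ has $(a,x,x')\in W$, so $x$ and $x'$ receive different colours. Therefore $\dor(P_a)\le f(a)$.
\end{proof}

\begin{corollary}\label{co:pr}
The sets of the form $\{a:P_a\text{ is partition regular}\}$ are exactly the $\Pi^0_2$ subsets of $\N$, and families of degree at most $4$ suffice. In particular, there is $n$ such that partition regularity of equations of degree at most $4$ in $n$ variables is $\Pi^0_2$-complete, hence undecidable.
\end{corollary}
\begin{proof}
If $f$ is lower semicomputable, then $\{a:f(a)=\infty\}$ is $\Pi^0_2$. Conversely, let $S=\{a:\forall k\,\exists m\;R(a,k,m)\}$, with $R$ computable. Then $S=\{a:f(a)=\infty\}$ for the lower semicomputable function $f(a)=\sup\{r\in\N:\forall k\le r\,\exists m\;R(a,k,m)\}$. Now apply Theorem~\ref{thm:dor}. For the last assertion, take $S$ to be $\Pi^0_2$-complete.
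\end{proof}

\begin{remark}
The equations in the proof of Theorem~\ref{thm:dor} have the same degree of regularity over $\Z\setminus\{0\}$, which is the setting of~\cite{FJM}. For the lower bound, restrict the colouring to $\N$. The upper bound is unchanged, because Theorem~\ref{thm:dprm}(3) allows negative witnesses.
\end{remark}

\section{Examples}\label{sec:eg}

We first locate ample ultrafilters among the classes considered in~\cite{selfdiv}, then turn to equations.

\begin{example}
\leavevmode
\begin{enumerate}
\item The ample ultrafilters form a closed left ideal of $(\beta\N,\odot)$. Closedness is clear from the definition, and every member of $u\odot w$ contains a dilate of a member of $w$. Hence some $\odot$-minimal ultrafilters are ample.
\item Division-linear ultrafilters, that is, those containing a set $A$ linearly ordered by divisibility, are self-divisible but not ample. Indeed, if $x>x'$ are in $A$, then $x-x'\ge x/2$. So $A-A$ has $O(\log^2M)$ elements in $[1,M]$, and $(A-A)\cdot(A-A)$ has density zero.
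\end{enumerate}
\end{example}

Rado's boundedness conjecture asserts that the degree of regularity of a linear equation, when finite, is bounded in terms of the number of variables; see~\cite{FK}. For quartic equations there is no computable bound, even in terms of the coefficients.

\begin{example}
\leavevmode
\begin{enumerate}
\item Taking $f(a)=a$ in Theorem~\ref{thm:dor}, we obtain a single family in which every finite positive degree of regularity occurs.
\item Let $f(a)$ be the running time of the $a$-th Turing machine on empty input. Then $P_a$ is partition regular if and only if this machine does not halt. The finite values of $\dor(P_a)$ are bounded by no computable function of $a$, since such a bound would solve the halting problem.
\item All our constructions are effective. So one can write down an equation whose degree of regularity is the number of pairs of twin primes, and which is thus partition regular if and only if the twin prime conjecture holds.
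\item Let $\mathsf T$ be a computably axiomatised theory whose arithmetical consequences are true. A $\Pi^0_2$-complete set is neither c.e.\ nor the complement of a c.e.\ set. Hence some partition regular equation is not provably so in $\mathsf T$, and some equation that fails to be partition regular does not provably fail.
\end{enumerate}
\end{example}

The \emph{Rado number} $R_P(r)$ of a partition regular $P$ is the least $M$ such that every $r$-colouring of $\{1,\ldots,M\}$ admits a monochromatic solution. Exhaustive search shows that $R_P$ is computable. This is the only upper bound on its growth.

\begin{proposition}
For every computable $g\colon\N\to\N$ there is a partition regular $P$ of degree at most $4$ such that $R_P(r)\ge g(r)$ for all $r$.
\end{proposition}
\begin{proof}
We may assume that $g$ is increasing. Apply Theorem~\ref{thm:dprm} to
\[
W=\{(x,x')\in\N^2:x'=2^jx\text{ and }x\ge g(j)\text{ for some }j\ge1\}.
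\]
Partition regularity follows as in Theorem~\ref{thm:dor}, since the number $b$ there may be taken arbitrarily large. If we colour by $2$-adic valuation modulo $r$, then in a monochromatic solution $r\mid j$, so $x\ge g(j)\ge g(r)$.
\end{proof}

\section{A bit of density}\label{sec:density}

A set of positive density need not be ample: the odd numbers violate (A1). The remedy is to let the common denominator be a difference as well. For $A\subseteq\N$, let $\Delta(A)$ be the set of nonzero $d\in\Z$ such that $A\cap(A-d)$ is infinite.

\begin{lemma}\label{lemma:delta}
Let $\BD(A)>0$.
\begin{enumerate}
\item For all nonzero $t_1,\ldots,t_n\in\Q$ there is $d\in\N$ with $d,t_1d,\ldots,t_nd\in\Delta(A)$.
\item The set $\Delta(A)\cdot\Delta(A)$ is a test set.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $T$, $\mu$ and $E$ from Fact~\ref{fact:corr}. Every $d\neq0$ with $\mu(E\cap T^{-d}E)>0$ lies in $\Delta(A)$.

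For (1), let $b\in\N$ be a common denominator of the $t_i$. Poincar\'e recurrence, applied to $T^b\times T^{bt_1}\times\cdots\times T^{bt_n}$ and the set $E^{n+1}$, gives a return time $c\ge1$, and $d=bc$ is as required.

For (2), fix an integer $g\ge1/\mu(E)$. For each $b\in\N$, two of the sets $T^{-ib}E$, with $0\le i\le g$, meet in positive measure, so $\Delta(A)$ meets $\{b,\ldots,gb\}$. We conclude by (1) and Lemma~\ref{lemma:fish}.
\end{proof}

\begin{proposition}\label{pr:densedprm}
For every c.e.\ set $W\subseteq\Z^k$ there is a polynomial $P(x,y)$ over $\Z$, of degree at most $4$, such that the following hold for $x\in\Z^k$.
\begin{enumerate}
\item If $P(x,y)=0$ for a tuple $y$ of pairwise distinct integers, then $x\in W$.
\item If $x\in W$ and $\BD(A)>0$, then $P(x,y)=0$ for a tuple $y$ of pairwise distinct elements of $A$, all larger than the entries of $x$.
\end{enumerate}
\end{proposition}
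\begin{proof}
Let $P$ be the sum of the squares of the polynomials \eqref{eq:quadrics}, where now $d$ and $L_j$ stand for the linear forms
\[
d=y_0-y_0',\qquad L_j=(y_{j,1}-y_{j,2})+(y_{j,3}-y_{j,4}).
\]
If the unknowns take distinct values, then $d\ne0$, and (1) follows as in Theorem~\ref{thm:dprm}.

For (2), Lemma~\ref{lemma:delta}(2) and Corollary~\ref{co:system} give a solution $t$ of \eqref{eq:system} with $D=\Delta(A)$. Write each $t_j$ as $t_j'+t_j''$, with $t_j',t_j''$ nonzero rationals. By Lemma~\ref{lemma:delta}(1), there is $c\in\Delta(A)$ such that all $t_j'c$ and $t_j''c$ are in $\Delta(A)$. It suffices to arrange that
\[
y_0-y_0'=c,\qquad y_{j,1}-y_{j,2}=t_j'c,\qquad y_{j,3}-y_{j,4}=t_j''c,\qquad z_j-z_j'=t_j\quad(j\in J).
\]
These conditions involve disjoint pairs of unknowns, and each right-hand side lies in $\Delta(A)$. So we can satisfy them one after the other, each time with two distinct elements of $A$ that exceed the entries of $x$ and all earlier choices.
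\end{proof}

For the rest of the paper, partition $\N$ into the \emph{blocks} $B_n=[n!,(n+1)!)$, for $n\in\N$. A union of infinitely many blocks is thick.

\begin{theorem}\label{thm:density}
The sets of the form $\{a:P_a\text{ is density regular}\}$ are exactly the $\Pi^1_1$ subsets of $\N$, and families of degree at most $4$ suffice.
\end{theorem}
\begin{proof}
Both ``$\BD(A)>0$'' and ``$A$ contains a solution of $P_a=0$ with distinct coordinates'' are arithmetical, so every such set is $\Pi^1_1$.

Conversely, let $S$ and $T_a$ be as in Fact~\ref{fact:nf}(1). Enumerate $\omega^{<\omega}$ computably and without repetitions, and for $x\in B_n$ let $\tau_x$ be the $n$-th string. Apply Proposition~\ref{pr:densedprm} to
\[
W=\{(a,x,x')\in\N^3:\tau_x\notin T_a,\text{ or }\tau_x\text{ and }\tau_{x'}\text{ are incomparable}\}.
\]

Suppose that $a\in S$ and $\BD(A)>0$. Since blocks are finite, $\{\tau_x:x\in A\}$ is infinite, so it is not a chain in $T_a$. Hence there are distinct $x,x'\in A$ with $(a,x,x')\in W$, and these extend to a solution of $P_a=0$ in $A$ with pairwise distinct coordinates.

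Suppose that $a\notin S$, and let $A$ consist of those $x$ such that $\tau_x$ lies on a fixed infinite branch of $T_a$. Then $A$ is thick, and $(a,x,x')\notin W$ for all $x,x'\in A$. So $A$ contains no solution with pairwise distinct coordinates.
\end{proof}

\begin{remark}
Undecidability persists for translation-invariant equations. Given a lower semicomputable $f$, apply Proposition~\ref{pr:densedprm} to $\{(a,b)\in\N^2:b\le f(a)\}$, and consider $P(a,x'-x,y)=0$. The unknowns only occur through differences. The equation is density regular if $f(a)=\infty$, and otherwise it has no solution with distinct coordinates in $(f(a)+1)\N$.
\end{remark}

\section{A bit of descriptive set theory}\label{sec:ramsey}

For Ramsey partition regularity, the colouring will play the role of the universally quantified real $\alpha$ in Fact~\ref{fact:nf}(2). Each $\alpha\in2^\omega$ colours the clopen subsets of $2^\omega$ according to whether they contain $\alpha$, and $C,C'$ then have the same colour exactly when $\alpha$ lies in
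\[
E(C,C')=2^\omega\setminus(C\mathbin{\triangle}C').
\]
The next lemma recovers finitely many reals from an arbitrary finite colouring. As usual, $[s]$ is the set of infinite binary sequences extending $s$.

\begin{lemma}\label{lemma:kneser}
For every finite colouring of the clopen subsets of $2^\omega$ there are a colour $c$ and $\alpha_1,\ldots,\alpha_m\in2^\omega$, with $m\ge1$, such that for every $\ell\in\omega$ there are $C,C'$ of colour $c$ with $E(C,C')\subseteq\bigcup_{i\le m}[\alpha_i\rest\ell]$.
\end{lemma}
\begin{proof}
Let $m$ be twice the number of colours. For each $n$ with $2^n>m$, write $2^n=2k+m$, and identify a set of binary strings of length $n$ with the union of the corresponding cylinders. By Fact~\ref{fact:kneser}, there are disjoint $k$-element sets $C_n,C_n'$ of the same colour. Then $E(C_n,C_n')=[s_{n,1}]\cup\cdots\cup[s_{n,m}]$, where the $s_{n,i}$ are the $m$ remaining strings of length $n$. By compactness, we may pass to a subsequence along which the colour of $C_n$ is constant and, for each $i$, the strings $s_{n,i}$ converge to some $\alpha_i\in2^\omega$.
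\end{proof}

\begin{theorem}\label{thm:ramsey}
The sets of the form $\{a:P_a\text{ is Ramsey partition regular}\}$ are exactly the $\Pi^1_2$ subsets of $\N$, and families of degree at most $4$ suffice.
\end{theorem}
\begin{proof}
The definition has the form ``for every colouring there is $H$ with an arithmetical property'', so every such set is $\Pi^1_2$. Conversely, let $S$ and $T_a$ be as in Fact~\ref{fact:nf}(2).

\emph{Coding.} Fix uniformly computable bijections $\omega\to(2\times\omega)^m$, for $m\ge1$. We read a string $\rho\in\omega^{\ell+1}$ as a list of $m=\rho(0)+1$ pairs $(s_i,t_i)\in2^\ell\times\omega^\ell$, with $\rho(j+1)$ coding the $j$-th entries of all the pairs. Let $U_a$ be the computable tree consisting of the empty string and of those $\rho$ all of whose pairs lie in $T_a$. Put $V(\rho)=\bigcup_{i\le m}[s_i]$, and $V(\emptyset)=2^\omega$. Infinite branches $\delta$ of $U_a$ correspond to nonempty finite lists of branches $(\alpha_i,\beta_i)$ of $T_a$, and for these
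\begin{equation}\label{eq:V}
\bigcap_{\ell\in\omega}V(\delta\rest\ell)=\{\alpha_1,\ldots,\alpha_m\},
\end{equation}
the intersection being decreasing.

Let $\langle k,j\rangle$ be the Cantor pairing function, which is increasing in $j$ and satisfies $\langle k,j\rangle\ge k$. The $k$-th \emph{column} of a finite or infinite sequence $\sigma$ is the sequence $\sigma^{[k]}\colon j\mapsto\sigma(\langle k,j\rangle)$, taken as far as it is defined. Finally, fix a computable labelling $x\mapsto(\sigma_x,C_x)$ of $\N$ by pairs consisting of a string in $\omega^{<\omega}$ and a clopen subset of $2^\omega$. We choose it constant on each block and taking each value on infinitely many blocks, so that all its fibres are thick.

Let $W$ be the computable set of those $(a,x,x',z,z')\in\N^5$ such that, with $k=|\sigma_x|$ and $\rho=\sigma_{x'}^{[k]}$,
\[
\sigma_x\subsetneq\sigma_{x'},\qquad\rho\in U_a,\qquad E(C_z,C_{z'})\subseteq V(\rho).
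\]
Let $P(a,x,x',z,z',y)$ be given by Theorem~\ref{thm:dprm}. We show that $P_a$ is Ramsey partition regular in $x,x'$ if and only if $a\in S$.

\emph{Suppose that $a\notin S$.} Choose $\alpha$ such that no $(\alpha,\beta)$ is a branch of $T_a$, and colour $z\in\N$ according to whether $\alpha\in C_z$. Assume, towards a contradiction, that $H$ witnesses Ramsey partition regularity for this colouring. By Theorem~\ref{thm:dprm}, for all $x<x'$ in $H$ there are $z,z'$ of the same colour with $(a,x,x',z,z')\in W$. In particular, the strings $\sigma_x$, for $x\in H$, form a strictly increasing chain, with union some $\gamma\in\omega^\omega$.

Let $x=\min H$ and $\delta=\gamma^{[|\sigma_x|]}$. As $x'$ ranges over $H\setminus\{x\}$, the strings $\rho$ in the definition of $W$ are arbitrarily long initial segments of $\delta$. Each of them lies in $U_a$ and, since $z,z'$ have the same colour, satisfies $\alpha\in E(C_z,C_{z'})\subseteq V(\rho)$. So $\delta$ is a branch of $U_a$, and \eqref{eq:V} shows that $\alpha$ is the first coordinate of a branch of $T_a$, a contradiction.

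\emph{Suppose that $a\in S$}, and let $\N=A_1\cup\cdots\cup A_r$ be a colouring. By Proposition~\ref{pr:exist}, for each label $(\sigma,C)$ we can choose a colour $c(\sigma,C)$ whose class meets the fibre of $(\sigma,C)$ in an ample set.

We build $\gamma\in\omega^\omega$ one column at a time. At stage $k$, the string $\gamma\rest k$ is already determined, because positions below $k$ belong to columns of index below $k$. Apply Lemma~\ref{lemma:kneser} to the colouring $C\mapsto c(\gamma\rest k,C)$, obtaining a colour $c_k$ and reals $\alpha_1,\ldots,\alpha_m$. As $a\in S$, each $\alpha_i$ extends to a branch $(\alpha_i,\beta_i)$ of $T_a$. Let $\gamma^{[k]}$ be the branch of $U_a$ which codes this list.

Choose a colour $c$ such that $K=\{k:c_k=c\}$ is infinite. For $k\in K$, the class $A_c$ meets the fibre of some label $(\gamma\rest k,C)$ in an ample set. Hence $A_c$ is ample, and there is an increasing sequence $(x_k)_{k\in K}$ in $A_c$ with $\sigma_{x_k}=\gamma\rest k$. Let $H=\{x_k:k\in K\}$.

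Take $k<k'$ in $K$. The string $\rho=(\gamma\rest k')^{[k]}$ is an initial segment of $\gamma^{[k]}$, so it lies in $U_a$. By the choices made at stage $k$, there are $C,C'$ with $c(\gamma\rest k,C)=c(\gamma\rest k,C')=c$ and $E(C,C')\subseteq V(\rho)$. Pick $z,z'\in A_c$ with labels $(\gamma\rest k,C)$ and $(\gamma\rest k,C')$. Then $(a,x_k,x_{k'},z,z')\in W$ and, since $A_c$ is ample, Theorem~\ref{thm:dprm} completes $x_k,x_{k'},z,z'$ to a solution of $P_a=0$ inside $A_c$.
\end{proof}

\section{Concluding remarks and an open problem}\label{sec:end}

By Corollary~\ref{co:pr}, no $\Sigma^0_2$ condition on a polynomial characterises its partition regularity. This excludes not only decidable criteria, such as Rado's, but also all those asking for a finite object whose adequacy is checked by infinitely many effective tests, for instance one for each prime. By Theorem~\ref{thm:ramsey}, Ramsey partition regularity has no arithmetical characterisation at all. Classifications like those in~\cite{witnesses} must therefore be confined to special classes of equations.

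Our equations have many variables and are not homogeneous: the test for integrality enters through the terms $L_j-d(z_j-z_j')$ in \eqref{eq:quadrics}. In particular, we have not removed the hypothesis from the theorem of~\cite{FJM} on \emph{homogeneous} equations. Nor do our results bear on the linear boundedness conjecture, or on individual equations such as $x^2+y^2=z^2$. Between Rado's theorem and Corollary~\ref{co:pr}, two degrees remain.

\begin{problem}
Is partition regularity over $\N$ decidable for a single equation of degree $2$? What about degree $3$?
\end{problem}

\begin{thebibliography}{99}

\bibitem{BLM} J.~M.~Barrett, M.~Lupini and J.~Moreira, \emph{On Rado conditions for nonlinear Diophantine equations}, European J. Combin. 94 (2021), 103277.

\bibitem{davis} M.~Davis, \emph{Hilbert's tenth problem is unsolvable}, Amer. Math. Monthly 80 (1973), 233--269.

\bibitem{denef} J.~Denef, \emph{Hilbert's tenth problem for quadratic rings}, Proc. Amer. Math. Soc. 48 (1975), 214--220.

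\bibitem{DL} M.~Di Nasso and L.~Luperi Baglini, \emph{Ramsey properties of nonlinear Diophantine equations}, Adv. Math. 324 (2018), 84--117.

\bibitem{witnesses} M.~Di Nasso, L.~Luperi Baglini, M.~Mamino, R.~Mennuni and M.~Ragosta, \emph{Ramsey's witnesses}, arXiv:2503.09246.

\bibitem{selfdiv} M.~Di Nasso, L.~Luperi Baglini, R.~Mennuni, M.~Pierobon and M.~Ragosta, \emph{Self-divisible ultrafilters and congruences in $\beta\Z$}, arXiv preprint, February 2023.

\bibitem{quotients} M.~Di Nasso, L.~Luperi Baglini, R.~Mennuni, M.~Ragosta and A.~Vegnuti, \emph{Monochromatic sums and quotients in $\N$}, arXiv:2603.03115.

\bibitem{FJM} S.~Farhangi, S.~Jackson and B.~Mance, \emph{Undecidability in the Ramsey theory of polynomial equations and Hilbert's tenth problem}, arXiv preprint.

\bibitem{fish} A.~Fish, \emph{On product of difference sets for sets of positive density}, Proc. Amer. Math. Soc. 146 (2018), 3449--3453.

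\bibitem{FK} J.~Fox and D.~J.~Kleitman, \emph{On Rado's boundedness conjecture}, J. Combin. Theory Ser. A 113 (2006), 84--100.

\bibitem{furstenberg} H.~Furstenberg, \emph{Recurrence in Ergodic Theory and Combinatorial Number Theory}, Princeton University Press, 1981.

\bibitem{HS} N.~Hindman and D.~Strauss, \emph{Algebra in the Stone--\v Cech Compactification}, 2nd ed., De Gruyter, 2012.

\bibitem{lovasz} L.~Lov\'asz, \emph{Kneser's conjecture, chromatic number, and homotopy}, J. Combin. Theory Ser. A 25 (1978), 319--324.

\bibitem{moreira} J.~Moreira, \emph{Monochromatic sums and products in $\N$}, Ann. of Math. 185 (2017), 1069--1090.

\bibitem{moschovakis} Y.~N.~Moschovakis, \emph{Descriptive Set Theory}, 2nd ed., American Mathematical Society, 2009.

\bibitem{openai} OpenAI, \emph{Monochromatic finite sums and products in the positive integers}, preprint, 2026, \url{https://github.com/openai/math}.

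\bibitem{rado} R.~Rado, \emph{Studien zur Kombinatorik}, Math. Z. 36 (1933), 424--480.

\end{thebibliography}
\end{document}
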